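\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\begin{document}

\title{Worst-Case Analysis of the Optimal LLL Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The LLL algorithm for lattice basis reduction has a parameter $\delta$ and runs in polynomial time for every fixed $\delta<1$. Whether it also does so for the optimal value $\delta=1$ is a long-standing question, previously answered only in fixed dimension. We show that it does not. With the textbook order of swaps, the algorithm makes $2^{n/2-1}$ swaps on some $n$-dimensional bases with $O(n)$-bit entries. On other bases it makes $2^{\Omega(n)}$ swaps however the swaps are chosen. Large entries are not the cause: by encoding exponentially fine differences as sums of fractions with small prime denominators, we obtain bases of $d$ zero-one vectors on which every execution makes $2^{\Omega(d^{1/3})}$ swaps. Finally, predicting the output of the textbook algorithm is PSPACE-hard, even for zero-one bases.
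\end{abstract}

\section{Introduction}
\label{Sec:Intro}

Lattice basis reduction is a basic tool in computer algebra, integer programming and cryptanalysis \cite{NV10}. Many of its uses rest on the algorithm of Lenstra, Lenstra and Lov\'asz \cite{LLL82}, known as LLL. This algorithm is a local search. It swaps two neighboring basis vectors whenever the swap multiplies a certain squared length by less than $\delta$, and it stops when no such swap is left.

The parameter $\delta$ governs both quality and speed. The guarantee on the output improves as $\delta$ grows, and it is best at $\delta=1$, where every improving swap is made. This version is called the \emph{optimal LLL algorithm} \cite{A03}. The running time analysis, in contrast, needs $\delta<1$. For $d$ integer vectors of length at most $X$, it bounds the number of swaps by $O(d^2\log X/\log(1/\delta))$. At $\delta=1$ the same argument shows only that the algorithm stops.

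Traditionally, this gap has been approached from above. The experiments of Lagarias and Odlyzko \cite{LO85} suggested that $\delta=1$ remains efficient, and Akhavi \cite{A03} and Lenstra \cite{L01} proved polynomial bounds in every fixed dimension. The case of growing dimension was left open.

In this work, we approach it from below and study three questions. Does the optimal LLL algorithm stop after polynomially many swaps? If not, does it help to choose the swaps more cleverly, or to allow only small entries? Can its output be computed quickly by other means?

\subsection{Main Results}

All three answers are negative, the last one unless $\mathrm{P}=\mathrm{PSPACE}$.

(1) For the textbook order of swaps, we construct $n\times n$ bases with $O(n)$-bit entries that need at least $2^{n/2-1}$ swaps (Theorem~\ref{thm:textbook}). This already happens for $\delta=1-2^{-O(n)}$. So the factor $1/\log(1/\delta)$ in the classical bound cannot be replaced by a polynomial in the dimension and $\log\frac{1}{1-\delta}$.

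(2) For an arbitrary order of swaps, we construct $n\times n$ bases with $O(n\log n)$-bit entries on which \emph{every} execution makes $2^{\Omega(n)}$ swaps (Theorem~\ref{thm:any}).

(3) For zero-one bases of rank $d$, we prove a lower bound of $2^{\Omega(d^{1/3})}$, again for every execution (Theorem~\ref{thm:zeroone}). Hence the optimal LLL algorithm is not even pseudo-polynomial.

(4) We prove that predicting the output of the textbook algorithm on zero-one bases is PSPACE-hard (Theorem~\ref{thm:pspace}).

These results concern the algorithm. They do not settle whether a different method can find \emph{some} basis that is reduced for $\delta=1$ in polynomial time.

The proofs have two main technical ingredients.

(1) On a nearly orthonormal basis, LLL only permutes the vectors. It sorts them, but the comparison of two neighbors depends on the set of vectors before them. We show that any linear dependence with symmetric coefficients can be prescribed, and we use this freedom to build counters and circuits.

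(2) The coefficients must have exponentially different magnitudes, whereas zero-one vectors have small integer inner products. We bridge this gap with Gram--Schmidt projection. Projecting away from an auxiliary vector subtracts a fraction with a small prime denominator from an inner product. Polynomially many such fractions produce any prescribed value to exponential precision.

\subsection{Related Work}

The work of Akhavi \cite{A03} and Lenstra \cite{L01} is the closest to our question. Akhavi shows that in fixed dimension the number of iterations at $\delta=1$ is linear in the input size. Lenstra studies the same limiting case in the language of flags of sublattices. Neither bound is polynomial when the dimension varies. To our knowledge, no superpolynomial lower bound was known for any order of swaps.

Our second ingredient comes from Deng, Gan, Li, Li and Qi \cite{DGLLQ23}. They prove that finding a pure Nash equilibrium of a customer attraction game is PLS-complete even with unit weights and unit values. To do so, they scale exponentially large edge weights into $[0,1]$, write each as a sum of fractions with small prime denominators, and implement the fractions by dummy agents. Lemma~\ref{lem:fraction} below is their decomposition, and our auxiliary vectors take the place of their dummy agents. This idea is what gives Theorems~\ref{thm:zeroone} and~\ref{thm:pspace} for zero-one bases. Wojtczak \cite{W18} used prime denominators earlier to prove strong NP-hardness of problems with rational data.

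Our paper is also related to lower bounds for local search. Recursions that run a smaller instance several times go back to Klee and Minty \cite{KM72}. Instances on which every improving sequence is exponentially long are known for Max-Cut \cite{SY91} and for sparse constraint problems \cite{KV26}. PSPACE-hardness through iterated circuits was proved for simplex pivoting rules in \cite{APR14,FS15}. Kraiczy and Elkind \cite{KE24} show that local search for proportional approval voting can take superpolynomial time once its improvement threshold is removed, which parallels the passage to $\delta=1$. Our constructions follow the spirit of these works, but use none of their results.

\subsection{Roadmap}

Section~\ref{Sec:Pre} defines the algorithm and a combinatorial model of it. Section~\ref{Sec:textbook} treats the textbook order of swaps, and Section~\ref{Sec:any} treats arbitrary orders. Section~\ref{Sec:zeroone} moves the constructions to zero-one bases. Section~\ref{Sec:output} studies the output of the algorithm, and Section~\ref{Sec:conclusion} lists open problems.

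\section{Model and Preliminaries}
\label{Sec:Pre}

A \emph{basis} of rank $d$ is a list $b_1,\dots,b_d$ of linearly independent vectors in $\mathbb{Z}^m$. Let $P_k$ be the projection onto the orthogonal complement of $b_1,\dots,b_{k-1}$. Write $b_k^*=P_kb_k$ and $\mu_{ij}=\langle b_i,b_j^*\rangle/\|b_j^*\|^2$ for $j<i$.

\begin{definition}
For $1/4<\delta\le1$, a basis is \emph{$\delta$-reduced} if $|\mu_{ij}|\le1/2$ for all $j<i$, and for all $k<d$,
\begin{equation}
\|P_kb_{k+1}\|^2\ \ge\ \delta\,\|b_k^*\|^2. \label{eq:lovasz}
\end{equation}
\end{definition}

LLL has two kinds of steps. If $|\mu_{ij}|>1/2$, a \emph{translation} subtracts $b_j$ times the integer nearest to $\mu_{ij}$ from $b_i$. If \eqref{eq:lovasz} fails at $k$, a \emph{swap} exchanges $b_k$ and $b_{k+1}$. An \emph{execution} is any sequence of these steps that ends in a $\delta$-reduced basis. The \emph{textbook algorithm} \cite{LLL82} works from left to right, translating as it goes, and always swaps at the smallest index where \eqref{eq:lovasz} fails.

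Next we introduce the combinatorial model.

\begin{definition}
An \emph{ordering system} is a triple $(V,w,h)$, where
\begin{itemize}
\item $V$ is a set of at least two \emph{elements};
\item $w$ is a symmetric integer matrix of \emph{weights} on $V$, with zero diagonal;
\item $h\in\mathbb{Z}^V$ is the \emph{field}.
\end{itemize}
An integer $A\ge1$ is a \emph{bound} for the system if $|h_a|+\sum_b|w_{ab}|\le A$ for all $a\in V$.
\end{definition}

For $a\notin S\subseteq V$, define
$$F_a(S)=h_a+\sum_{b\in S}w_{ab}-\sum_{b\notin S}w_{ab},\qquad \lambda_a=F_a(\emptyset).$$
Thus $F_a(S)=\lambda_a+2\sum_{b\in S}w_{ab}$. An \emph{order} lists $V$ from left to right. The \emph{force} $F_a$ on $a$ in an order is $F_a(S)$, where $S$ is the set of elements before $a$. One may think of it as pushing $a$ to the right.

Suppose that $a$ stands immediately before $b$, and that $S$ is the set of elements before both. The \emph{gain} of this pair is
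\begin{align}
g(a,b)&=F_a(S)-F_b(S)\ =\ F_a-F_b+2w_{ab}\label{eq:gain}\\
&=h_a-h_b+\sum_{j\in S}(w_{aj}-w_{bj})-\sum_{j\notin S\cup\{a,b\}}(w_{aj}-w_{bj}).\label{eq:gain2}
\end{align}
We use three immediate properties.
\begin{itemize}
\item The gain depends only on $a$, $b$ and $S$. Swapping the pair negates it.
\item Reversing the order and negating the field preserves all gains. We call this \emph{mirror symmetry}.
\item A swap adds its gain to $\sum_ah_a\operatorname{pos}(a)+\sum_{\{a,b\}}w_{ab}|\operatorname{pos}(a)-\operatorname{pos}(b)|$, where $\operatorname{pos}$ denotes position. So every sequence of swaps with positive gains is finite.
\end{itemize}

\begin{definition}
A \emph{run} is a finite sequence of swaps of adjacent pairs, each with gain at least $0$. An order is \emph{stable} if no pair has positive gain, and a run is \emph{complete} if it ends in a stable order. The \emph{leftmost run} swaps the leftmost pair with positive gain until the order is stable. It is \emph{clean} if all pairs to the left of each swapped pair, and all pairs of the final order, have negative gain.
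\end{definition}

We write $\sigma\xrightarrow{h}\sigma'$ if the leftmost run from $\sigma$ under the field $h$ is clean and ends in $\sigma'$. The last definition links the model to LLL.

\begin{definition}\label{def:sim}
Consider a basis consisting of some \emph{anchor} vectors, possibly none, followed by one vector $v_a$ for each $a\in V$. It \emph{simulates} $(V,w,h)$ with margin $\gamma$ if the following hold for every arrangement of the $v_a$ after the anchors and every $\delta\in[1-\gamma,1]$.
\begin{itemize}
\item All $|\mu_{ij}|$ are less than $1/2$.
\item Condition \eqref{eq:lovasz} holds whenever $b_k$ is an anchor.
\item Condition \eqref{eq:lovasz} fails at pairs with positive gain and holds at pairs with negative gain.
\end{itemize}
\end{definition}

On such a basis no translation is ever made and the anchors never move. Every execution is therefore a complete run. If the leftmost run is clean, the textbook algorithm follows it exactly.

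\section{Warm-up: The Textbook Swap Order}
\label{Sec:textbook}

We start with the textbook algorithm. It finishes all work on a prefix of the basis before it looks further, so it is the easiest to steer. We first build an ordering system with a long leftmost run, and then turn ordering systems into bases.

\begin{theorem}\label{thm:textbook}
There is a constant $C$ such that the following holds for every even $n\ge4$. Some basis of rank $n$ in $\mathbb{Z}^n$, with entries of $O(n)$ bits, makes the textbook algorithm perform at least $2^{n/2-1}$ swaps for every $\delta\in[1-2^{-Cn},1]$.
\end{theorem}

Intuitively, an element that moves from the right of a block to its left changes the field felt inside the block. The block then has to be sorted again. The next lemma uses such elements, which we call \emph{tokens}, to apply a prescribed list of fields.

Let $h^0,\dots,h^q$, with $q\ge1$, be fields for the same elements and weights $(B,w)$. We call them \emph{compatible with bound $A$} if they are congruent modulo $2$, the integer $A$ is a bound for each $(B,w,h^i)$, and $\sum_a|h^i_a-h^{i-1}_a|\le A$ for $1\le i\le q$.

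\begin{lemma}\label{lem:sequencer}
Let $h^0,\dots,h^q$ be compatible with bound $A$. One can add two lists $Y^0,Y^1$ of $q$ tokens each, and define two fields $H^0,H^1$ compatible with bound $4q(q+1)(q+2)A$, with the following property. If
$\sigma_0\xrightarrow{h^0}\sigma_1\xrightarrow{h^1}\cdots\xrightarrow{h^q}\sigma_{q+1}$,
then for $s\in\{0,1\}$,
$$(Y^{1-s},\sigma_0,Y^s)\xrightarrow{H^s}(Y^s,\sigma_{q+1},Y^{1-s}).$$
The swaps between elements of $B$ in this run are exactly those of the $q+1$ given runs.
\end{lemma}

\begin{proof}
Write $Y^s=(y^s_1,\dots,y^s_q)$. The weight between $y^s_i$ and $a\in B$ is $(h^i_a-h^{i-1}_a)/2$, and the weights between tokens are $0$. With $K=2(q+2)A$, set
$$H^s_a=h^q_a\quad(a\in B),\qquad H^s_{y^s_i}=-(q+1-i)K,\qquad H^s_{y^{1-s}_i}=iK.$$
The two fields are congruent modulo $2$, and they differ by $2q(q+1)K$ in total. This number is also a bound for both systems, as claimed.

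Fix $s$. Call the tokens of $Y^s$ \emph{early} and those of $Y^{1-s}$ \emph{late}. The absolute weights at a token sum to at most $A/2$. For an element of $B$, the absolute field and weights sum to at most $(q+1)A$. By \eqref{eq:gain2}, a pair $(a,b)$ containing a token therefore has nonzero gain, with the sign of $H^s_a-H^s_b$.

Now take a pair inside $B$ that is preceded by exactly the tokens $y^s_1,\dots,y^s_i$, where $0\le i\le q$. The tokens add $(h^i-h^0)-(h^q-h^0)$ to the field $h^q$. So the pair has the same gain as in $(B,w,h^i)$.

Call the elements of $B$ that precede all tokens the \emph{front}. It is initially empty. Pairs in the front feel the field $h^0$. If one of them has positive gain, the leftmost such pair is swapped, and this is the next swap of the run $\sigma_0\xrightarrow{h^0}\sigma_1$. Otherwise all their gains are negative, because that run is clean. Then the next element of $B$ moves left through the late tokens and joins the front. Eventually the order is $(\sigma_1,Y^{1-s},Y^s)$.

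Next $y^s_1$ moves to the first position. While it moves, the pairs to its left keep their negative gains. All of $B$ then feels $h^1$ and performs $\sigma_1\xrightarrow{h^1}\sigma_2$. After that, $y^s_2$ moves left until it stands right after $y^s_1$, and $B$ performs $\sigma_2\xrightarrow{h^2}\sigma_3$. Continuing in this way gives the stated final order. At each step all pairs to the left of the swap have negative gain, and so do all pairs at the end. Hence the run is clean. \qed
\end{proof}

Applying the lemma repeatedly doubles the work at the price of two more elements. Define a \emph{pass} to be the leftmost runs under $h^0,\dots,h^q$, performed in turn.

\begin{lemma}\label{lem:repeat}
Let $h^0,\dots,h^q$ be compatible with bound $A$, and suppose that no gain is ever zero under these fields. Given $k\ge0$ and an order $\sigma$ of $B$, one can compute in time polynomial in $k$ and the input size
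\begin{itemize}
\item a system on $|B|+2q+2k$ elements with bound $4q(q+1)(q+2)24^kA$, and
\item an initial order whose leftmost run is clean, and whose swaps between elements of $B$ are those of $2^k$ consecutive passes from $\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi(\sigma)$ be the result of one pass from $\sigma$. We construct compatible fields $H^0_k,H^1_k$ and two ways $\omega^0_k,\omega^1_k$ of surrounding an order of $B$ by fixed lists of tokens, such that for all $\sigma$ and $s$,
$$\omega_k^{1-s}(\sigma)\xrightarrow{H^s_k}\omega_k^s\bigl(\Pi^{2^k}(\sigma)\bigr)$$
performs $2^k$ passes. For $k=0$ this is Lemma~\ref{lem:sequencer}. Given level $k$, the runs under $H^0_k$ and then $H^1_k$ take $\omega^1_k(\sigma)$ to $\omega^1_k(\Pi^{2^{k+1}}(\sigma))$. Apply Lemma~\ref{lem:sequencer} with $q=1$ to these two fields, and put $\omega^s_{k+1}(\sigma)=(y^s,\omega^1_k(\sigma),y^{1-s})$. This adds two elements and multiplies the bound by $24$. \qed
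\end{proof}

We now turn to lattices. Given a system $(V,w,h)$ with $n$ elements and bound $A$, let $\varepsilon=1/(256n^2A^2)$ and define the symmetric matrix $G^*$ by
\begin{equation}
G^*_{aa}=1+\varepsilon^2\lambda_a,\qquad G^*_{ab}=\varepsilon\sqrt{2A-2w_{ab}}\quad(a\ne b).\label{eq:target}
\end{equation}

\begin{lemma}\label{lem:gram}
Let $G$ be a symmetric matrix whose entries are within $\varepsilon^3$ of those of $G^*$. Then all entries of $G-I$ are at most $1/(8n)$ in absolute value, so the eigenvalues of $G$ lie in $[7/8,9/8]$. Any vectors $(v_a)_{a\in V}$ whose Gram matrix is a positive multiple of $G$ satisfy the conditions of Definition~\ref{def:sim}, without anchors and with margin $\varepsilon^2/3$.
\end{lemma}

\begin{proof}
All entries of $G-I$ are at most $\beta=3\varepsilon\sqrt A\le1/(8n)$ in absolute value. This gives the first claim. The conditions are invariant under scaling, so assume that the Gram matrix is $G$.

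For $a,b\notin S$, project $v_a$ and $v_b$ orthogonally to all $v_j$ with $j\in S$. The projections have inner product
$$G^S_{ab}=G_{ab}-G_{aS}G_{SS}^{-1}G_{Sb}.$$
We have $\|G_{SS}^{-1}-I\|\le2n\beta$ and $\|G_{Sa}\|^2\le n\beta^2$. Also $G^S_{aa}\in[7/8,9/8]$, by the eigenvalue bound. For $a\ne b$ we get $|G^S_{ab}|\le\beta+2n\beta^2\le1/8$. Hence $|\mu_{ij}|\le1/7$ in every arrangement.

By \eqref{eq:target},
$$G^*_{aa}-\sum_{j\in S}(G^*_{aj})^2=1+\varepsilon^2\bigl(F_a(S)-2A|S|\bigr).$$
Replacing $G^*$ by $G$ changes each term on the left by at most $\varepsilon^3$. Replacing $G_{SS}^{-1}$ by $I$ changes $G^S_{aa}$ by at most $2n^2\beta^3$. So $G^S_{aa}$ differs from the right-hand side by at most
$$(n+1)\varepsilon^3+2n^2\beta^3\le56n^2A^2\varepsilon^3<\varepsilon^2/4.$$
For an adjacent pair $(a,b)$ after the set $S$, it follows that
$$\bigl|G^S_{aa}-G^S_{bb}-\varepsilon^2g(a,b)\bigr|<\varepsilon^2/2.$$
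Condition \eqref{eq:lovasz} at this pair reads $G^S_{bb}\ge\delta G^S_{aa}$. It holds if $g(a,b)\le-1$. If $g(a,b)\ge1$, then $G^S_{bb}<G^S_{aa}-\varepsilon^2/2\le(1-\varepsilon^2/3)G^S_{aa}$, and it fails. \qed
\end{proof}

\begin{lemma}\label{lem:integer}
A system with $n$ elements and bound $A$ is simulated with margin $\varepsilon^2/3$ by a basis of rank $n$ in $\mathbb{Z}^n$ whose entries have $O(\log(nA))$ bits.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gram}, $G^*$ is positive definite. The rows of its symmetric square root have Gram matrix $G^*$ and length at most $\sqrt{9/8}$. Multiply them by $K=2n/\varepsilon^3$ and round each entry to the nearest integer. After dividing by $K$, each row has moved by at most $\sqrt n/(2K)$. Each inner product has thus moved by at most $2n/K=\varepsilon^3$, and Lemma~\ref{lem:gram} applies. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:textbook}]
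Take $B=\{a,b\}$, $w=0$, $h^0=(1,-1)$ and $h^1=(-1,1)$. These fields are compatible with bound $4$, and a pass from $(a,b)$ makes two swaps and returns to $(a,b)$. Lemma~\ref{lem:repeat} with $k=n/2-2$ gives a system with $n$ elements, bound $2^{O(n)}$, and a clean leftmost run of at least $2^{n/2-1}$ swaps. Apply Lemma~\ref{lem:integer}, noting that $\varepsilon=2^{-O(n)}$. \qed
\end{proof}

\section{The Arbitrary Swap Order}
\label{Sec:any}

In Section~\ref{Sec:textbook}, a token waits for the inner block only because the textbook algorithm does not look at it. Another rule could move the token at once and skip most of the work. In this section, we force the waiting by the weights themselves.

\begin{theorem}\label{thm:any}
For every $k\ge0$ and $n=8k+2$, there is a basis of rank $n$ in $\mathbb{Z}^n$, with entries of $O(n\log n)$ bits, on which every execution with $\delta=1$ makes at least $3^k$ swaps.
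\end{theorem}

The building block is a system that announces the end of its work by bringing a designated element to the first position. For a set $\mathcal R$ of orders, let $\overline{\mathcal R}$ be the set of their reversals.

\begin{definition}
A \emph{switch of length $L$} is an ordering system $(V,w,h)$ with a nonempty set $\mathcal R$ of orders and a \emph{flag} $x\in V$, such that:
\begin{itemize}
\item[(S1)] $\lambda_a\ge\lambda_x+2$ for all $a\ne x$.
\item[(S2)] Every run that starts in $\mathcal R$ and ends with $x$ first has at least $L$ swaps and ends in $\overline{\mathcal R}$.
\item[(S3)] Every complete run that starts in $\mathcal R$ ends with $x$ first.
\end{itemize}
Its \emph{size} is the least bound $A$ of the system that also satisfies $\sum_a|h_a|\le A$.
\end{definition}

By (S1), once $x$ is first it stays first. By mirror symmetry, the same statements hold for the field $-h$, with ``last'' in place of ``first'' and with $\mathcal R$ and $\overline{\mathcal R}$ exchanged. Theorem~\ref{thm:any} follows by iterating the next lemma.

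\begin{lemma}\label{lem:triple}
From a switch of length $L$ and size $A$ on $n$ elements, one can construct a switch of length $3L$ and size at most $400nA$ on $n+8$ elements.
\end{lemma}

\begin{proof}
Let the given switch be $(B,w,h)$, with orders $\mathcal R$ and flag $x$. We add tokens $z_1,\dots,z_8$, which will cross $B$ one after another. Odd tokens move right and even tokens move left, and we write $s_j=(-1)^{j+1}$ for the direction of $z_j$.

Each token releases the next one by passing it. The \emph{triggers} $z_3$ and $z_6$ reverse the field inside $B$. The \emph{monitors} $z_1$, $z_4$ and $z_7$ can enter $B$ only by passing $x$, so they wait until $B$ has finished. The token $z_8$ is the new flag.

\medskip\noindent\textbf{Construction.}
Put $c=7A$, $\kappa=20A$ and $R=\kappa(n-1)$. Let $c_1=\dots=c_6=c$, $c_7=3c$ and $c_0=c_8=0$. Let
$$r_1=r_4=r_7=\lambda_x+1,\qquad r_2=r_3=r_5=r_6=7A,\qquad r_8=4c.$$
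Throughout, $\lambda$ refers to the given switch. Note that $|\lambda_x+1|\le2A$. The new weights $w'$ and field $h'$ are as follows.
\begin{itemize}
\item $w'_{ab}=w_{ab}-\kappa$ for distinct $a,b\in B$.
\item $w'_{z_3a}=w'_{z_6a}=h_a$ for $a\in B$.
\item $w'_{z_jz_{j+1}}=c_j$ for $1\le j\le7$. All other weights are $0$.
\item $h'_a=h_a$ for $a\in B$, and $h'_{z_j}=s_j(R+r_j-c_{j-1}+c_j)$.
\end{itemize}
Let $\mathcal R'$ consist of all orders that list the odd tokens in any order, then an order in $\mathcal R$, and then the even tokens in any order. Since $|h'_{z_j}|\le R+7c$, we have $\sum|h'|\le A+8(R+7c)\le400nA$. The absolute field and weights sum to at most $R+3A$ at an element of $B$, and to at most $R+11c+A$ at a token. So the size is as claimed.

\medskip\noindent\textbf{Step 1: Forces and gains.}
Two tokens with consecutive indices have \emph{met} if the even one precedes the odd one. Let $\alpha_j=1$ if $j>1$ and $z_j$ has not met $z_{j-1}$. Let $\alpha'_j=1$ if $j<8$ and $z_j$ has met $z_{j+1}$. Otherwise these numbers are $0$. In every order,
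\begin{equation}
s_jF_{z_j}=R+r_j-2c_{j-1}\alpha_j+2c_j\alpha'_j+\tau_j,\qquad|\tau_j|\le A,\label{eq:token}
\end{equation}
where $\tau_j$ comes from the weights to $B$ and is $0$ unless $z_j$ is a trigger. If $a$ is the $i$-th element of $B$ from the left, then
\begin{equation}
F_a=R-2\kappa(i-1)+\phi h_a+\sum_{b\in B\text{ before }a}w_{ab}-\sum_{b\in B\text{ after }a}w_{ab}.\label{eq:inner}
\end{equation}
Here $\phi=1\pm1\pm1$, where each trigger contributes $+1$ if it precedes $a$ and $-1$ otherwise.

A swap of $z_j$ with an element $a\in B$ is \emph{forward} if $z_j$ moves in direction $s_j$, and \emph{backward} otherwise. Let $a$ be the $i$-th element of $B$ counted from the side where $z_j$ starts. By \eqref{eq:gain}, \eqref{eq:token} and \eqref{eq:inner}, the forward swap has gain
$$r_j-2c_{j-1}\alpha_j+2c_j\alpha'_j+2\kappa(i-1)+\theta,\qquad|\theta|\le6A.$$
The error $\theta$ consists of $\tau_j$, the last three terms of \eqref{eq:inner}, and $2w'_{z_ja}$. We record four facts about this gain.
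\begin{itemize}
\item[(a)] If $\alpha_j=1$, $\alpha'_j=0$ and $i=1$, it is negative.
\item[(b)] If $\alpha_j=0$ and $i\ge2$, it is positive.
\item[(c)] If $\alpha_j=0$ and $z_j$ is not a monitor, it is positive.
\item[(d)] If $z_j$ is a monitor, $\alpha_j=\alpha'_j=0$, $i=1$, and $\phi=s_j$ at $a$, it equals $\lambda_x+1-\lambda_a$. By (S1), this is positive for $a=x$ and negative otherwise.
\end{itemize}
The first three follow from the choice of constants. For (d), observe that \eqref{eq:token} gives $s_jF_{z_j}=R+r_j$ and \eqref{eq:inner} gives $s_jF_a=R+\lambda_a$.

\medskip\noindent\textbf{Step 2: The tokens cross one at a time.}
A token is \emph{waiting} if it lies on its starting side of all of $B$. It has \emph{arrived} if it lies on the other side of all of $B$, and it is \emph{crossing} otherwise. Consider any run from $\mathcal R'$. We claim that it has no backward swap, and that at each time there is a \emph{stage} $j\in\{1,\dots,9\}$ such that
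\begin{itemize}
\item $z_l$ has arrived for $l<j$ and is waiting for $l>j$;
\item $z_j$ has not arrived, if $j\le8$.
\end{itemize}
We also claim that a monitor enters $B$ only by passing $x$.

Suppose that the claims hold so far, and consider the next swap. For $l>j$, the tokens $z_{l\pm1}$ start on the side opposite to $z_l$ and have not arrived. So $z_l$ has met neither of them, and by (a) it cannot enter $B$. For $l<j$, we have $\alpha_l=0$. A backward swap of $z_l$ would undo a forward swap with $i=n\ge2$, so its gain is negative by (b).

Now consider $z_j$. If it is crossing, or is waiting next to $B$, then $\alpha_j=\alpha'_j=0$. If it is a monitor, then also $\phi=s_j$ on all of $B$, since $\phi$ equals $1,-1,1$ in stages $1,4,7$. By (d), a monitor can enter only by passing $x$. A backward swap of $z_j$ would undo a forward swap with $i\ge2$, or the swap by which $z_j$ entered. These have positive gain by (b), (c) and (d). So no backward swap is possible, and the claims follow.

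\medskip\noindent\textbf{Step 3: The block $B$ performs three runs.}
In \eqref{eq:gain2}, the constant $\kappa$ cancels for a pair inside $B$. Such a pair therefore has the same gain as in $(B,w,\phi h)$. Say that its swap has type $1$ if the pair lies after $z_3$, type $3$ if it lies after $z_6$, and type $2$ otherwise. By Step 2 the types are exclusive, and they have $\phi=1,-1,1$ respectively.

A swap of higher type can precede one of lower type only if both occur while the same trigger is crossing. The earlier swap then uses positions of $B$ that the trigger has passed, and the later one uses positions that it has not passed. Swaps at disjoint positions commute and do not affect each other's gains. So we may group the swaps by type. This gives three consecutive runs $\rho_1,\rho_2,\rho_3$ of $B$, under the fields $h,-h,h$, which lead to the current order of $B$. Moreover, the orders of $B$ seen in stages $1,4,7$ occur in $\rho_1,\rho_2,\rho_3$ respectively.

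The run $\rho_1$ starts in $\mathcal R$. If $z_1$ has entered $B$, then $x$ was first at that time and stays first in $\rho_1$. By (S2), $\rho_1$ has at least $L$ swaps and ends in $\overline{\mathcal R}$. If $z_4$ has entered, the mirror statement shows that $\rho_2$ has at least $L$ swaps and ends in $\mathcal R$. If $z_7$ has entered, then likewise $\rho_3$ has at least $L$ swaps and ends in $\overline{\mathcal R}$.

\medskip\noindent\textbf{Step 4: The new system is a switch.}
By \eqref{eq:token}, every token always satisfies
\begin{equation}
s_jF_{z_j}\ge R-2c-3A>0.\label{eq:positive}
\end{equation}
If $z_8$ has met $z_7$, its force is $-(R+4c)$. The force on any other even token is at least $-(R+2c+8A)$, which is larger by $6A$. Odd tokens have positive force, and so does an element of $B$ in the first position, by \eqref{eq:inner}. This proves (S1) for $z_8$.

If a run from $\mathcal R'$ ends with $z_8$ first, then all tokens have arrived. By Step 3, the run has at least $3L$ swaps and ends in $\overline{\mathcal R'}$. This proves (S2).

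For (S3), consider the stable order at the end of a complete run. By (b), no token is crossing. By \eqref{eq:gain} and \eqref{eq:positive}, no odd token stands immediately before an even token. So on each side of $B$, the waiting tokens are closer to $B$ than the arrived ones.

Suppose that the stage is some $j\le8$. Then $\alpha_j=0$, so $s_jF_{z_j}\ge R-3A$. Every other waiting token $z_l$ on the same side has $\alpha_l=1$ and $\alpha'_l=0$, so $s_lF_{z_l}\le R-6A$. The weight between $z_j$ and $z_l$ is $0$. Stability thus forces $z_j$ to stand next to $B$.

If $z_j$ is not a monitor, this contradicts (c). If $j=1$, $4$ or $7$, then the run $\rho_1$, $\rho_2$ or $\rho_3$, respectively, is complete. By (S3) for $B$, or its mirror image, the neighbor of $z_j$ is $x$. This contradicts (d).

Hence all tokens have arrived. Among the even tokens, $z_8$ has the strictly smallest force, and the weights between them are $0$. So stability puts $z_8$ first. \qed
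\end{proof}

\begin{proof}[of Theorem~\ref{thm:any}]
The system on $\{y,x\}$ with $w=0$, $h_y=2$, $h_x=0$ and $\mathcal R=\{(y,x)\}$ is a switch of length $1$. Applying Lemma~\ref{lem:triple} $k$ times gives a switch of length $3^k$ on $n$ elements, with size $2^{O(n\log n)}$. By (S2) and (S3), every complete run from its set $\mathcal R$ has at least $3^k$ swaps. Now apply Lemma~\ref{lem:integer}. \qed
\end{proof}

\section{The Zero-One Bases}
\label{Sec:zeroone}

So far, our bases have exponentially large entries, because the comparisons in Lemma~\ref{lem:gram} are exponentially close. One might hope that small entries prevent such near ties. We show that they do not.

\begin{theorem}\label{thm:zeroone}
For infinitely many $d$, there is a basis of $d$ vectors in $\{0,1\}^m$, with $m=d^{O(1)}$, on which every execution with $\delta=1$ makes $2^{\Omega(d^{1/3})}$ swaps. Each coordinate is $1$ in at most two of the vectors.
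\end{theorem}

The inner products of zero-one vectors are small integers, so they cannot encode $G^*$ directly. However, LLL compares projections. We place mutually orthogonal anchors at the start of the basis, with squared lengths that are four times small primes. Projecting away from them subtracts a sum of fractions from each inner product. The following fact, which is the arithmetic core of the reduction in \cite{DGLLQ23}, says that such sums can take any value we need. Let $p_1<p_2<\cdots$ be the primes.

\begin{lemma}\label{lem:fraction}
Let $M=p_1\cdots p_\ell$. For every $t\in\frac1M\mathbb{Z}$, one can compute in polynomial time integers $0\le c_i<p_i$ such that $t+\sum_{i=1}^\ell c_i/p_i$ is an integer.
\end{lemma}

\begin{proof}
As $M/p_i$ is invertible modulo $p_i$, we can choose $c_i$ so that $p_i$ divides $Mt+c_iM/p_i$. Then every $p_i$ divides $Mt+\sum_jc_jM/p_j$, and so does $M$. \qed
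\end{proof}

\begin{lemma}\label{lem:zeroone}
Let a system have $n$ elements and bound $A$, and let $\ell$ be minimal with $M=p_1\cdots p_\ell\ge\varepsilon^{-3}$. In time polynomial in $n$ and $\log A$, one can compute a zero-one basis that simulates the system with margin $\varepsilon^2/3$. It has rank $O(n^2\ell)$ and $O(n^2\ell p_\ell)$ coordinates. Each coordinate is $1$ in at most two vectors, and each vector has a coordinate in which it alone is $1$.
\end{lemma}

\begin{proof}
By Chebyshev's estimates, $p_\ell=O(\log(nA))$ and $\ell=O(p_\ell/\log p_\ell)$. Put $N=16n\ell p_\ell$ and
$$\Gamma_{ab}=\lfloor MNG^*_{ab}\rfloor/M.$$
These numbers are nonnegative, and they can be computed with integer square roots. Lemma~\ref{lem:gram} applies to $\Gamma/N$. Our goal is to make $\Gamma$ the Gram matrix of the vectors $v_a$ after projection away from the anchors.

\medskip\noindent\textbf{Choosing the anchors.}
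Each anchor $u$ is described by a prime $p_u\le p_\ell$ and a vector $z_u\in\mathbb{Z}_{\ge0}^V$ whose entries sum to at most $p_u$. We choose them so that
$$Q=\Gamma+\sum_u\frac{z_uz_u^{T}}{p_u}$$
is an integer matrix. Write $e_a$ for the unit vectors of $\mathbb{Z}^V$.
\begin{itemize}
\item For each unordered pair $\{a,b\}$, apply Lemma~\ref{lem:fraction} to $\Gamma_{ab}$. For each $i$, create an anchor with prime $p_i$ and vector $e_a+c_ie_b$. This makes $Q_{ab}$ an integer, and affects no other off-diagonal entry.
\item For each $a$, the diagonal entry accumulated so far lies in $\frac1M\mathbb{Z}$. Apply Lemma~\ref{lem:fraction} to it. Every residue modulo a prime is a sum of two squares, so we can find $0\le x_i,y_i<p_i$ with $x_i^2+y_i^2\equiv c_i\pmod{p_i}$. Create two anchors with prime $p_i$ and vectors $x_ie_a$ and $y_ie_a$. This makes $Q_{aa}$ an integer.
\end{itemize}
There are $O(n^2\ell)$ anchors, and at most $(n+1)\ell$ of them involve any given $a$.

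\medskip\noindent\textbf{Constructing the vectors.}
We prescribe that distinct anchors are orthogonal, and that
$$\|u\|^2=4p_u,\qquad\langle u,v_a\rangle=2z_u(a),\qquad\langle v_a,v_b\rangle=Q_{ab}.$$
This is a symmetric matrix of nonnegative integers. It is strictly diagonally dominant. Indeed, the off-diagonal entries in the row of $u$ sum to at most $2p_u$. For $b\ne a$ we have $Q_{ab}\le N/(8n)+\ell$. So the off-diagonal entries in the row of $v_a$ sum to at most
$$N/8+n\ell+2(n+1)\ell p_\ell\le3N/8<7N/8\le Q_{aa}.$$

Such a matrix is the Gram matrix of zero-one vectors. For each two vectors with prescribed inner product $t$, create $t$ coordinates in which exactly these two are $1$. Then give each vector enough private coordinates to reach its prescribed squared length. By strict dominance, each vector gets at least one private coordinate, so the vectors are linearly independent. The number of coordinates is at most the trace, which is $O(n^2\ell p_\ell)$.

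\medskip\noindent\textbf{Verifying the simulation.}
List the anchors in order of nondecreasing length, followed by the $v_a$. After projection away from the anchors, the $v_a$ have Gram matrix
$$Q-\sum_u\frac{(2z_u)(2z_u)^T}{4p_u}=\Gamma.$$
By Lemma~\ref{lem:gram}, all conditions of Definition~\ref{def:sim} that involve only the $v_a$ hold.

The coefficient $\mu$ is $0$ between two anchors. Between $v_a$ and $u$ it is $z_u(a)/(2p_u)<1/2$. Condition \eqref{eq:lovasz} holds between consecutive anchors because they are orthogonal and sorted. It holds after the last anchor because $\Gamma_{aa}\ge7N/8\ge4p_\ell$ for every $a$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:zeroone}]
Apply Lemma~\ref{lem:zeroone} to the switch from the proof of Theorem~\ref{thm:any}. Here $\log A=O(n\log n)$, so $p_\ell=O(n\log n)$ and $\ell=O(n)$. The rank satisfies $n\le d=O(n^3)$, the number of coordinates is $O(n^4\log n)$, and every execution makes at least $3^{(n-2)/8}$ swaps. \qed
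\end{proof}

LLL is often stated for square matrices. The lower bound carries over to them, with polynomially bounded entries.

\begin{corollary}
Each basis in Theorem~\ref{thm:zeroone} extends to a nonsingular $m\times m$ integer matrix, with entries at most $2dm$, on which every execution with $\delta=1$ makes $2^{\Omega(d^{1/3})}$ swaps.
\end{corollary}

\begin{proof}
Let $B$ be the $d\times m$ matrix of the basis, so its operator norm is $\|B\|\le\sqrt{dm}$. Choose one private coordinate for each row, and let $J$ be the set of the other coordinates. Append the rows $Ke_j$ for $j\in J$, where $K=2dm$.

Let $y\ne0$ be an integer vector supported on $J$, let $\xi\in\mathbb{R}^d$, and put $\Delta=\|Ky-\xi B\|$. The chosen private coordinates give $\|\xi\|\le\Delta$. Therefore $K\le\Delta+\|B\|\Delta$, which implies $\Delta\ge\|B\|$. Thus every lattice vector outside the span of $B$ has distance at least $\|B\|$ from that span, and $\|B\|$ bounds the length of every row of $B$. So \eqref{eq:lovasz} never fails at index $d$, and the first $d$ vectors undergo an execution of their own. \qed
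\end{proof}

\section{The Output of the Algorithm}
\label{Sec:output}

A slow algorithm may still have an output that is easy to compute in some other way. In this section, we rule this out for the textbook algorithm, unless $\mathrm{P}=\mathrm{PSPACE}$.

\begin{theorem}\label{thm:pspace}
Given a zero-one basis and two of its vectors $v$ and $v'$, it is PSPACE-hard to decide whether $v$ comes after $v'$ in the output of the textbook algorithm with $\delta=1$. This holds even for bases that the algorithm only permutes.
\end{theorem}

\begin{proof}
We reduce from circuit iteration. Given a Boolean circuit $C:\{0,1\}^r\to\{0,1\}^r$ and $\xi\in\{0,1\}^r$, this problem asks whether the first bit is $1$ after $C$ has been applied $2^r$ times to $\xi$. It is PSPACE-hard: let $C$ be the transition map of a polynomial-space machine that fixes halting configurations, and let the first bit mark acceptance.

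We build a memory in which one pass applies $C$ once. Lemma~\ref{lem:repeat} then supplies $2^r$ passes.

\medskip\noindent\textbf{The program.}
Assume that $C$ consists of NOR gates with one or two inputs. By appending negations, we may assume that there are $r$ \emph{output gates}, the $i$-th of which computes the negation of the $i$-th bit of $C$. We may also assume that output gates read only other gates and are read by no gate. Call the remaining gates \emph{inner}.

Create a one-bit \emph{cell} for each input and each gate. Form an undirected graph by joining each gate to the cells it reads, and joining output gate $i$ to input $i$. We use two instructions. The instruction $\mathrm{reset}(e)$ sets cell $e$ to $0$. The instruction $\mathrm{try}(e)$ sets $e$ to $1$ if all its neighbors are $0$, and otherwise does nothing. Consider the following program.
\begin{enumerate}
\item Reset all gates, and then try the inner gates in topological order.
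\item Reset the inputs, and then try the output gates.
\item Reset the inner gates, and then try the inputs.
\end{enumerate}
Whenever a cell is tried, it is $0$, and so are all neighbors that it does not read. Here input $i$ is regarded as reading output gate $i$. So each tried cell takes the NOR of the cells it reads, and the program replaces the contents $\xi$ of the inputs by $C(\xi)$.

\medskip\noindent\textbf{The ordering system.}
Let $D$ be the number of cells and $R=10D$. The elements are the cells and two more elements $o_1,o_2$. Neighboring cells have weight $1$, the weight $w_{o_1o_2}$ is $-(R+1)$, and all other weights are $0$.

Each instruction on a cell $e$ is represented by a field. It is $-1$ at $o_1$, it is $1$ at $o_2$, and it is $0$ at all cells other than $e$. At $e$, it is $-2R$ for $\mathrm{reset}(e)$ and $R+1-\deg(e)$ for $\mathrm{try}(e)$.

A memory state is represented by any order in which $o_1$ immediately precedes $o_2$, the cells with value $0$ precede both, and the cells with value $1$ follow both. We claim that every complete run under the field of an instruction executes that instruction.

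The pair $(o_1,o_2)$ has gain $-2$, so it is never swapped. The forces on $o_1$ and $o_2$ are therefore always $R$ and $-R$. Every cell other than $e$ has force at most $D$ in absolute value. Such a cell can pass neither $o_1$ from the left nor $o_2$ from the right, so it keeps its value.

Under $\mathrm{reset}(e)$ we have $F_e\le-2R+D$. Every pair $(a,e)$ has positive gain, so $e$ ends in the first position and has value $0$.

Under $\mathrm{try}(e)$ we have $F_e\ge R+1-2D$. A pair $(e,a)$ has positive gain whenever $a$ is a cell or $o_2$. In particular, if $e$ has value $1$, it keeps it. When $e$ stands immediately before $o_1$, its force is $R+1-2\nu$, where $\nu$ is the number of its neighbors with value $1$. So the pair $(e,o_1)$ has gain $1-2\nu$. If $\nu\ge1$, then $e$ cannot pass $o_1$. If $\nu=0$, then $e$ moves right until it has passed $o_1$ and $o_2$, and cannot return. This proves the claim.

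\medskip\noindent\textbf{Repeating the program.}
To remove ties, number the elements $1,\dots,D+2$. Multiply all weights and fields by $2(D+2)$, and add each element's number to its entry in every field. All gains become nonzero, and nonzero gains keep their signs. So a complete run of the new system is a complete run of the old one. The fields of the successive instructions are now compatible, with a polynomial bound, and one pass executes the program.

Apply Lemma~\ref{lem:repeat} with $k=r$, starting from an order that stores $\xi$ in the inputs. Then apply Lemma~\ref{lem:zeroone}. Both steps take polynomial time. On the resulting basis, the textbook algorithm performs $2^r$ passes. In its output, the vector of the first input cell comes after $v_{o_2}$ if and only if the circuit iteration instance has answer yes. \qed
\end{proof}

\section{Conclusions and Future Work}
\label{Sec:conclusion}

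We have shown that the optimal LLL algorithm is not polynomial. Neither the choice of swaps nor a restriction to zero-one entries changes this, and the output of the textbook algorithm is PSPACE-hard to predict.

Several questions remain. First, finding any $1$-reduced basis is a problem in PLS, and we do not know whether it is polynomial or PLS-complete. Our instances do not decide this, since repeatedly choosing the vector $v_a$ with the shortest projection reduces them at once. Second, we do not know whether the exponent $1/3$ in Theorem~\ref{thm:zeroone} can be raised to $1$. Finally, it would be interesting to obtain superpolynomial lower bounds for LLL with deep insertions \cite{SE94} at a fixed $\delta<1$, where near ties are of no help.

\begin{thebibliography}{99}

\bibitem{APR14}
Adler, I., Papadimitriou, C.H., Rubinstein, A.: On simplex pivoting rules and complexity theory. In: IPCO (2014)

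\bibitem{A03}
Akhavi, A.: The optimal LLL algorithm is still polynomial in fixed dimension. Theoretical Computer Science 297, 3--23 (2003)

\bibitem{DGLLQ23}
Deng, X., Gan, H., Li, N., Li, W., Qi, Q.: Equilibrium analysis of customer attraction games. arXiv:2307.07174 (2023)

\bibitem{FS15}
Fearnley, J., Savani, R.: The complexity of the simplex method. In: STOC (2015)

\bibitem{KV26}
Kaznatcheev, A., Volgering, W.: All ascents exponential from valued constraint graphs of pathwidth three. arXiv:2601.16156 (2026)

\bibitem{KM72}
Klee, V., Minty, G.J.: How good is the simplex algorithm? In: Inequalities III, pp. 159--175. Academic Press (1972)

\bibitem{KE24}
Kraiczy, S., Elkind, E.: A lower bound for local search proportional approval voting. In: ESA (2024)

\bibitem{LO85}
Lagarias, J.C., Odlyzko, A.M.: Solving low-density subset sum problems. Journal of the ACM 32, 229--246 (1985)

\bibitem{LLL82}
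Lenstra, A.K., Lenstra, H.W., Lov\'asz, L.: Factoring polynomials with rational coefficients. Mathematische Annalen 261, 515--534 (1982)

\bibitem{L01}
Lenstra, H.W.: Flags and lattice basis reduction. In: European Congress of Mathematics (Barcelona, 2000), vol. I, pp. 37--51. Birkh\"auser (2001)

\bibitem{NV10}
Nguyen, P.Q., Vall\'ee, B. (eds.): The LLL Algorithm: Survey and Applications. Springer (2010)

\bibitem{SY91}
Sch\"affer, A.A., Yannakakis, M.: Simple local search problems that are hard to solve. SIAM Journal on Computing 20, 56--87 (1991)

\bibitem{SE94}
Schnorr, C.P., Euchner, M.: Lattice basis reduction: improved practical algorithms and solving subset sum problems. Mathematical Programming 66, 181--199 (1994)

\bibitem{W18}
Wojtczak, D.: On strong NP-completeness of rational problems. In: CSR (2018)

\end{thebibliography}

\end{document}
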